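\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\bA}{\mathsf A}
\newcommand{\bB}{\mathsf B}
\newcommand{\bC}{\mathsf C}
\newcommand{\bD}{\mathsf D}
\newcommand{\bE}{\mathsf E}
\newcommand{\bH}{\mathsf H}
\newcommand{\bL}{\mathsf L}
\newcommand{\bS}{\mathsf S}
\newcommand{\bG}{\mathbf G}
\newcommand{\br}{\mathbf r}
\newcommand{\m}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{proposition}{Proposition}

\title{Central values of symmetric cube $L$-functions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
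\maketitle

\section{Introduction.}

Let $f$ be a newform of even weight $k$, squarefree level and trivial
character, and normalise all $L$-functions to have centre $1/2$. Kim and
Shahidi \cite{KiS} showed that $L(s,\Sym^3f)$ is entire. It has a functional
equation with sign $\pm1$, and
\begin{equation}\label{factor}
L(s,f\times f\times f)=L(s,\Sym^3f)\,L(s,f)^2 .
\end{equation}
Call $f$ \emph{admissible} if the signs of $L(s,f)$ and $L(s,\Sym^3f)$ are both
$+1$. If $f$ is not admissible then (\ref{factor}) vanishes at the centre. The
philosophy of Katz and Sarnak \cite{KaS} predicts that it rarely vanishes for
any other reason.

\begin{conj}\label{conj}
Fix a squarefree level greater than $1$, and order the admissible newforms of
that level by weight. Those with $L(1/2,\Sym^3f)L(1/2,f)=0$ have density zero.
\end{conj}

Much is known in degrees two and three. In level one, a positive proportion of
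the values $L(1/2,f)$ are non-zero by \cite{IS} and \cite{BF}, and Jin
\cite{Jin} has recently shown by a $2$-adic argument that all those of sign
$+1$ are. Khan \cite{Khan} obtained a positive proportion for the symmetric
square. For the symmetric cube, Hoffstein, Jung and Lee \cite{HJL} used the
criterion of \cite{GJR} to find infinitely many non-zero central values over
$\Q(\sqrt{-3})$; see also \cite{CFS}. Huang and S\"odergren \cite{HS} find
$\gg T^{10/9-\varepsilon}$ of them among the $\asymp T^2$ Maass forms of level
one and spectral parameter at most $T$. We know of no result in the literature
giving a positive proportion.

In level one the symmetric cube of a holomorphic form has sign $-1$. In level
$3$ its sign is that of $a_3(f)$, and $f$ is admissible exactly when
$a_3(f)>0$ and $k\equiv2\bmod4$. The number of admissible forms of level $3$ and
weight at most $K$ is asymptotic to $K^2/96$.

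\begin{theorem}\label{main}
Conjecture \ref{conj} holds in level $3$. More precisely, there is a $\delta>0$
such that
$$L(1/2,\Sym^3f)\,L(1/2,f)\neq0$$
for all but $O(K^{2-\delta})$ of the admissible newforms of level $3$ and weight
at most $K$.
\end{theorem}

An admissible form $f$ of level $3$ and weight $4b+2$ corresponds to a linear
functional $\varphi_f$ on binary forms of degree $4b$ (see \S\ref{forms}). Put
$$\Theta=\big([P_1,P_2][P_2,P_3][P_3,P_1]\big)^{2b},\qquad
\Pi(f)=\varphi_f^{\otimes3}(\Theta),$$
where $[P,P']$ is the determinant of two vectors in the plane. Harris and Kudla
\cite{HK} proved that a triple product $L$-function is non-zero at the centre if
and only if the trilinear period is non-zero on some quaternion algebra. The
number $\Pi(f)$ is such a period. So by (\ref{factor}) it is enough to prove

\begin{theorem}\label{period}
There is a $\delta>0$ such that $\Pi(f)=0$ for at most $O(K^{2-\delta})$ forms
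with $b\le K$.
\end{theorem}

One can also view $\varphi_f$ as a spherical harmonic $Y_f$ of degree $2b$.

\begin{cor}
The third moment $\int_{S^2}Y_f^3$ is non-zero for all but $O(K^{2-\delta})$
forms with $b\le K$.
\end{cor}

\begin{proof}
Integration of a triple product is a non-zero invariant trilinear form on the
harmonics of a given even degree, and such a form is unique up to a scalar.
\end{proof}

The proof is $2$-adic. We first compute the valuations of the periods exactly
near the boundary of weight space. Jensen's formula then shows that the period
of an eigenform of slope about $4n$ is rarely small, provided that the weight is
much larger than $n$. This does not yet prove anything about a typical
classical form, whose slope is comparable to its weight. To reach those forms
we show that the period, as a function of the weight, is very close to a
combination of the solutions of a linear recurrence of bounded order. Many
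zeros at small weights would propagate along this recurrence and produce many
small periods at large weights.

Several of the tools are due to others. The use of an explicit triangular
factorisation to control a $2$-adic operator is from Buzzard and Calegari
\cite{BC}, whose matrix is essentially the case $c=\xi=0$ of (\ref{hjm}). The
determinant we need is Krattenthaler's \cite{Kr1}. The products of our pivots
play the part of the coefficients of the ghost series of \cite{BP} and
\cite{LTXZ}. Lemma \ref{halo} is an estimate of the type proved in \cite{BK} and
\cite{LWX}. Interpolating $\Theta$ is the idea behind the balanced $p$-adic
$L$-functions of \cite{GS} and \cite{Hsieh}. Lemma \ref{SML} is an approximate
version of the theorem of B\'ezivin \cite{Bez} and Methfessel \cite{Met} on zeros
of recurrence sequences, and uses Szemer\'edi's cube argument \cite{Sz}. Lemma
\ref{poles} follows Abbott, Kedlaya and Roe \cite{AKR}.

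\section{Level Three}

Fix an embedding of $\overline\Q$ in $\C_2$. All absolute values are $2$-adic,
and $v_2(2)=1$. Let $K$ be a large integer, put $N=K+1$, and let $A$ be the power
of $2$ in $[K^{10},2K^{10})$. We write $Q$ for a bound of the form $K^{O(1)}$ and
$\Lambda$ for a bound of the form $2^{O(\log^2K)}$. Both may change from line to
line. We also write $t^{[m]}=t^m/m!$, $(t)_m=t(t+1)\cdots(t+m-1)$ and
$t_+=\max(t,0)$.

\subsection{Binary forms}\label{forms}

Let $X,Y,Z$ be pairwise independent linear forms in two variables with
$X+Y+Z=0$, and let $V_k$ be the space of forms of degree $k$. Put
$$x=X(Y-Z),\quad y=Y(Z-X),\quad z=Z(X-Y),\quad q=XY+YZ+ZX .$$
Then $x+y+z=0$ and $q^2=x^2-yz$. With $[P,P']=XY'-X'Y$ we have
\begin{equation}\label{bracket}
-6[P,P']^2=3xx'+(y-z)(y'-z')-4qq'.
\end{equation}

The quaternion algebra with $i^2=-1$ and $j^2=-3$ is ramified at $3$ and
$\infty$. It has class number one. In the maximal order
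$\Z\langle i,(1+j)/2\rangle$ the units modulo $\pm1$ form a group $S_3$, and the
elements of norm $2$ form the double coset of $1+i$. We split the algebra so
that a unit $\omega$ of order $3$ permutes $X,Y,Z$ cyclically and $i$ acts as
$\sqrt{-1}\,\sigma$, where $\sigma$ exchanges $Y$ and $Z$. The element
$W=j/\sqrt3$ fixes $q$ and negates $x,y,z$. The element $R=1+i$ acts by
$$x\mapsto2x,\qquad y-z\mapsto\pm4\sqrt{-1}\,q,\qquad
q\mapsto\pm\sqrt{-1}\,(y-z),\qquad yz\mapsto5x^2-4yz .$$

The invariants of $\sigma$ and $W$ in $V_{4b}$ form the space $\mathcal P_b$ of
homogeneous polynomials of degree $b$ in $x^2$ and $yz$. On it, $R^2=16^b$. Those
also fixed by $\omega$ form the space $\mathcal S_b$ of symmetric polynomials of
degree $2b$ in $x,y,z$, which has dimension $\lfloor b/3\rfloor+1$. By the
Eichler--Jacquet--Langlands correspondence, for $b\ge1$ the Hecke eigenlines in
$\mathcal S_b$ correspond bijectively to the admissible newforms of weight
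$4b+2$. Here $T_2=\Tr\circ R$, where $\Tr=1+\omega+\omega^2$. (For example
$T_2(x^2-yz)=-6(x^2-yz)$, and the newform of weight $6$ has $a_2=-6$ and
$a_3=9$.) We let $\varphi_f$ be the eigenfunctional on $\mathcal S_b$ attached
to $f$, extended to $V_{4b}$ so as to be invariant under $\omega$, $\sigma$ and
$W$.

Put $H=\omega+\omega^2$ and $U=RH$, acting on $\mathcal P_b$.

\begin{lemma}\label{stab}
The eigenvalues of $U$ of valuation less than $2b$, counted with multiplicity,
are roots of the polynomials $T^2-a_2(f)T+2^{4b+1}$ for distinct forms $f$. If
$\alpha$ is such a root for $f$, there is a functional $\mu\ne0$ with
$\mu U=\alpha\mu$ such that $\mu R$ is proportional to $\varphi_f$ on
$\mathcal S_b$.
\end{lemma}

\begin{proof}
For $F\in\mathcal S_b$ we have $UF=2RF$ and $URF=RT_2F-16^bF$. Modulo
$\mathcal S_b+R\mathcal S_b$ we have $U=-R$, with eigenvalues $\pm4^b$. Each of
the quadratics has at most one root of valuation less than $2b$, and the first
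claim follows. For the second, put $\psi=\varphi_f\Tr$, so that $\psi\Tr=3\psi$
and $\psi R\Tr=a_2(f)\psi$. Then $\mu=\psi-\alpha^{-1}\psi R$ satisfies
$\mu U=\alpha\mu$ and $\mu R\Tr=(\alpha-16^b/\alpha)\psi\ne0$.
\end{proof}

\subsection{A triangular factorisation}\label{LU}

In this subsection $x,y,z$ are any three variables with sum zero. Fix a degree
$e=2c+\xi$ with $\xi\in\{0,1\}$, and put $u=yz/x^2$ and $v=1/u$. A polynomial
$G(u)$ will stand for $G^x=x^eG(u)$, and a power series $F(v)$ for
$x^\xi(yz)^cF(v)$. The operator $H$ sends $G^x$ to the sum $G^y+G^z$ of its two
cyclic conjugates. By Waring's formula for $y^n+z^n$ we have
$Hu^m=\sum_jh_{j,m}v^j$, with integer coefficients
\begin{equation}\label{hjm}
h_{j,m}=(-1)^{c+j+m}\,\frac{(3m-e)\,(j+m-c-1)!}{(2j+\xi-m)!\,(2m-j-c-\xi)!}.
\end{equation}
The quotient of the two factorials involving $c$ is to be read as a rational
function of $c$. For $3n+3\le c$ define
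$$G_n=u^n\,{}_3F_2\!\left(\begin{matrix}1-\xi-n,\ n+\xi,\ e-3n\\
c+\xi-n+\frac12,\ c-2n+1\end{matrix};\frac v4\right),\qquad
\gamma_n=(-1)^c\frac{n!\,(2n+\xi-c)_n\,(2n-e)_{n+1}}{(2n+\xi)!\,(n-c)_{n+1-\xi}} .$$
The series terminates, and $G_n$ is a monic polynomial in $u$ of degree $n$.

\begin{lemma}\label{fact}
We have $HG_n=\gamma_nP_n$ with $P_n=v^n+O(v^{n+1})$. Let $P_n^*$ be the
functional on power series modulo $v^{n+1}$ with $P_n^*(P_m)=\delta_{m,n}$. If
$c\le K^{O(1)}$, then $\gamma_n^{\pm1}$ and all coefficients of $G_n$, $P_n$ and
$P_n^*$ are bounded by $Q$. For indices at most $c/3-1$, the coefficients at
distance $r$ from the $n$th, and the ratios $\gamma_{n\pm r}/\gamma_n$, are
rational functions of $c$ of degree $O(r)$.
\end{lemma}

\begin{proof}
Let $\epsilon_1+\epsilon_2+\epsilon_3=e+1$. Consider the third order Fuchsian
equations for forms of degree $e$ which are singular only at $xyz=0$, with
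exponents $\epsilon_i$ at each of these three points. Two of them differ by a
multiple of $(x\,dy-y\,dx)^3/(xyz)^2$, on which $S_3$ acts by the sign. So
exactly one is invariant under $y\leftrightarrow z$, and it is invariant under
$S_3$. It is the pull-back of the hypergeometric equation in $v/4$ with solution
$$x^{\epsilon_1}(yz)^{p}\;{}_3F_2\!\left(\begin{matrix}
\epsilon_1-p,\ \epsilon_2-p,\ \epsilon_3-p\\
1+\frac{\epsilon_1-\epsilon_2}2,\ 1+\frac{\epsilon_1-\epsilon_3}2\end{matrix};
\frac v4\right),\qquad p=\frac{e-\epsilon_1}2,$$
since the latter has exponents $0,1,\frac12$ and no logarithms at the branch
point $v=4$. (This is Bailey's cubic transformation \cite{Bailey}.)

Take the exponents $e-2n$, $2n+\xi$ and $1-\xi$. The first gives the solution
$G_n^x$. Hence $HG_n$ is a solution, and it is symmetric in $y$ and $z$. Modulo
$v^{c-n}$ it is therefore a multiple of the second solution, in which the
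coefficient of $v^j$ is
$$\frac{g_j}{g_n}\prod_{i=n}^{j-1}\frac{\alpha_i-\beta_n}{\beta_{i+1}-\beta_n},
\qquad\alpha_i=(i+\xi)^2,\quad\beta_i=(c-2i)^2,\quad
\frac{g_{i+1}}{g_i}=\frac{i+1-\xi-c}{i+\xi+\frac12}.$$
This is a triangular factorisation of $(h_{j,m})$, so the multiple is a ratio of
consecutive leading minors. It equals $\gamma_n$ by the evaluation
\cite[Theorem 40]{Kr1}
$$\det_{0\le i,j<n}\frac{(s+t+i+j-1)!}{(s+2i-j)!\,(t+2j-i)!}
=\prod_{i<n}\frac{i!\,(s+t+i-1)!\,(2s+t+2i)_i\,(s+2t+2i)_i}{(s+2i)!\,(t+2i)!},$$
taken at $s=\xi$ and $t=-c-\xi$. The matrix inversion of \cite{Kr2} gives
$$P_n^*(v^j)=\frac{g_n}{g_j}\cdot\frac{\alpha_j-\beta_j}{\alpha_n-\beta_n}
\prod_{i=j}^{n-1}\frac{\alpha_{i+1}-\beta_n}{\beta_i-\beta_n}.$$

The statement on degrees is now visible. A product of $r$ consecutive non-zero
integers of size $K^{O(1)}$ has valuation $r+O(\log K)$, and a product of $r$
halves of odd integers has valuation $-r$. In the formulae for $\gamma_n$, $G_n$
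and $P_n^*$ the main terms cancel. Finally $P_n=\gamma_n^{-1}HG_n$ and $H$ is
integral.
\end{proof}

\subsection{Weights near the boundary}

We return to the quadratic forms $x,y,z$, and apply \S\ref{LU} in degree
$a=2b+\xi$. Odd values of $a$ are needed only in Lemma \ref{jensen}. Put
$u=1+\rho^2=2+8t$. Then
$$RF=2^\xi(5-4u)^bF\Big(\frac4{5-4u}\Big),\qquad
UG=\sum_{\pm\rho}(2\rho-1)^a\,G\Big(\frac{-2(2\rho+1)}{(2\rho-1)^2}\Big).$$
For $\rho\equiv1\bmod2$ the second formula makes sense for all $a\in\C_2$ with
$|a|<2$. Let $U_N$ be the operator on polynomials of degree less than $N$
obtained by reducing $UG$ modulo $t^N$. Its entries are analytic in $a$. We
extend functionals on these polynomials by zero on $t^j$ for $j\ge N$.

Suppose that $\tau=v_2(4a)$ lies in $(1,2)$. Put $w=8a$, $s_0=-a\log(-3)$ and
$\kappa=s_0^2$, so that $v_2(w)=1+\tau$ and $v_2(\kappa)=2\tau$.

\begin{lemma}\label{halo}
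The eigenvalues $\lambda_0,\dots,\lambda_{N-1}$ of $U_N$ satisfy
$|\lambda_n|=|2w^n|$. For $\lambda_n$ there are an eigenfunctional $\mu$ and an
eigenvector $F=\sum F_l(wt)^{[l]}$ with
$$|\mu(F)|=|F_n|=1,\qquad|F_l|\le|\kappa/w|^{(l-n)_+},\qquad
|\mu((\kappa t)^{[l]})|\le|\mu(1)|=|\kappa/w|^n .$$
\end{lemma}

\begin{proof}
Let $\cD_\varpi$ be the ring of series $\sum c_m(\varpi t)^{[m]}$ with bounded
$c_m$, normed by $\sup|c_m|$. If $g$ has no constant term then
$\|g^{[m]}\|\le\|g\|^m$. We write $\equiv$ for congruence modulo elements of norm
less than $1$.

Define $\vartheta$ by $(2\rho+1)/(2\rho-1)=3\cdot9^\vartheta$. Then
$\rho\mapsto-\rho$ becomes $\vartheta\mapsto-1-\vartheta$. Put
$\tilde t=\vartheta(\vartheta+1)/2$ and
$$\Phi(s^2)=\frac{e^{s\vartheta}+e^{-s(1+\vartheta)}}{1+e^{-s}}
=\sum_m\phi_m(s^2)\,\tilde t^{\,[m]} .$$
The equation $\partial_\vartheta^2\Phi=s^2\Phi$ shows that the ratios
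$r_m=\phi_{m+1}/\phi_m$ satisfy $r_m=s^2/(2m+1+r_{m+1}/4)$. Hence
$\phi_m\in s^{2m}\Z_2[[s^2/4]]^\times$. From
$(1+32t/3)^{-1}=1+\frac52(\Phi(\log^29)-1)$ we get
$(\varpi\tilde t)^{[m]}\equiv(\varpi t)^{[m]}$ in $\cD_\varpi$ for $\varpi=w$ and
$\varpi=\kappa$. In both rings $(1+32t/3)^{a/2}\equiv1$. So the series
$\Phi_m=(1+32t/3)^{a/2}w^m\Phi^{(m)}(\kappa)/m!$ satisfy
\begin{equation}\label{Phi}
\Phi_m\equiv(wt)^{[m]}\ \text{ in }\cD_w,\qquad
(\kappa/w)^m\Phi_m\equiv\sum_l\binom lm(\kappa t)^{[l]}\ \text{ in }\cD_\kappa .
\end{equation}

In the formula for $U$ we have $(2\rho-1)^a=(1+32t/3)^{a/2}e^{s_0\vartheta}$. The
$t$-coordinate of the argument of $G$ is
$$t'=(3\cdot9^\vartheta-9\cdot81^\vartheta-2)/8
=-1+\sum_{j\ge1}8^{j-1}c_j\vartheta^{[j]},\qquad c_j\in\Z_2^\times .$$
Since $2<v_2(w)<3$, we have $(wt')^{[j]}\equiv(w\vartheta)^{[j]}$ in the ring
$\cD_w$ built on $\vartheta$. The sum over $\pm\rho$ of
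$e^{s_0\vartheta}(w\vartheta)^{[j]}$ is the coefficient of $T^j$ in
$(1+e^{-s})\Phi(s^2)$, where $s=s_0+wT$. Here $(1+e^{-s})/2\equiv1$ and
$(s^2-\kappa)/w^2\equiv T+T^2$. Therefore
$$U(wt)^{[j]}=\sum_m2w^mC_{m,j}\Phi_m,\qquad C_{m,j}\equiv\binom m{j-m}.$$
The matrix $C$ is integral and is congruent to an upper unitriangular matrix. By
(\ref{Phi}) and the Cauchy--Binet formula, the term indexed by $\{0,\dots,n-1\}$
dominates the $n$th coefficient of the characteristic polynomial. This gives
$|\lambda_n|$.

Scale $F$ so that $\max|F_l|=1$. Modulo $t^N$ we have $F=\sum x_m\Phi_m$ with
$x_m=2w^m(CF)_m/\lambda_n$. So $|x_m|\le|w|^{m-n}$, and (\ref{Phi}) gives
$|x_m|\le1$ and $x_m\equiv F_m$. Hence $F_m\equiv0$ for $m>n$ and
$(CF)_m\equiv0$ for $m<n$, which forces $|F_n|=1$. The bound for $F_l$ follows
from the second congruence in (\ref{Phi}).

Put $y_m=w^{m-n}\mu(\Phi_m)$, and scale $\mu$ so that $\max|y_m|=1$. The row
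vector of the values $\mu((wt)^{[l]})$ is a unit times $yC$. So it is integral,
and it is congruent to the vector of the $\mu(\Phi_l)$. This gives $y_m\equiv0$
for $m>n$. It also gives $(yC)_l\equiv0$ for $l<n$, whence $y_m\equiv0$ for
$m<n$. So $y_n$ and $\mu(F)$ are units. The numbers
$(\kappa/w)^{m-n}\mu(\Phi_m)$ are likewise $\equiv0$ for $m\ne n$. Inverting the
Pascal matrix in (\ref{Phi}) gives
$(w/\kappa)^n\mu((\kappa t)^{[l]})\equiv\binom nl y_n$.
\end{proof}

We now bring in the period. Let $a=2b$. For functionals on $V_{4b}$ put
$$\ell(\psi_1,\psi_2,\psi_3)=(\psi_1\otimes\psi_2\omega\otimes\psi_3\omega^2)(\Theta),
\qquad\ell(\psi)=\ell(\psi,\psi,\psi).$$
A functional $\m$ on power series in $v$ gives a functional
$\overline\m=\m\circ(1+\sigma)(1+W)$ on $V_{4b}$. The forms $x^{2j}(yz)^{b-j}$
are independent modulo $2$, so
\begin{equation}\label{even}
|\ell(\overline\m)|\le\sup_j|\m(v^j)|^3 .
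\end{equation}
By (\ref{bracket}) and the formulae for $R$, we have
$\ell(\overline{\mu R})=(7/9)^b\mu^{\otimes3}(\Omega)$, where
$$\Omega(t_1,t_2,t_3)=\sum\Big(\frac{N_{12}N_{23}N_{31}}{-21}\Big)^{a/2},\qquad
N_{ij}=-3-4\rho_i\rho_j+6(\rho_i-\rho_j)+2\zeta_i\zeta_j .$$
Here $\zeta_i^2=-3-4\rho_i^2$, and the sum is over the $64$ choices of the signs
of the $\rho_i$ and the $\zeta_i$.

\begin{lemma}\label{kernel}
The coefficients of $\Omega$ are analytic for $|a|<2$. For every integer $a$ we
have $\Omega\in\Z_2[[u_1-2,u_2-2,u_3-2]]$. If $\tau>1$ is close enough to $1$,
then $v_2(\Omega(0))=4+\tau$, and the functional $\mu$ of Lemma \ref{halo}
satisfies $|\mu^{\otimes3}(\Omega)|=|\Omega(0)\mu(1)^3|$.
\end{lemma}

\begin{proof}
Put $r_i=\rho_i-1$. Then $\zeta_i=\pm\sqrt{-7}\,\eta_i$, where
$\eta_i=1+\frac47r_i+\cdots$ lies in $1+2r_i\Z_2[[r_i]]$. So $N_{ij}(0)$ is $-21$
or $7$, and for either sign
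$$N_{ij}/N_{ij}(0)\equiv1-2(r_i-r_j)+4r_ir_j+2(\eta_i\eta_j-1)\pmod8 .$$
Modulo $8$, the product of these three series is independent of the signs, is
congruent to $1$ modulo $4$, and has no linear term. There are four choices
$\epsilon$ of the signs of the $\zeta_i$ up to a common sign, and the
corresponding summands are $c_\epsilon\exp(2ag_\epsilon)$. Here $c_\epsilon$ is
$441^{a/2}$ or $49^{a/2}$, and $g_\epsilon\in\Z_2[[r]]$ has no constant term, has
even linear terms, and is independent of $\epsilon$ modulo $2$. Thus $\Omega$ is
the sum of $2\sum_\epsilon c_\epsilon\exp(2ag_\epsilon)$ over the substitutions
$r_i\mapsto-2-r_i$. Since $u_i-2=r_i^2+2r_i$, the first two claims follow.

Evaluating the $64$ terms at $\rho_i=\pm1$ gives
$$\Omega(0)=4\big(21^a+3(1+5^a+7^a+9^a+15^a)\big),$$
where $n^a$ means $(n^2)^{a/2}$. The six powers are $(1+T)^l$, with $T=5^a-1$ and
$l\equiv5,0,1,2,6,4\bmod8$. So the bracket is $16+c_1T+c_2T^2+\cdots$, with
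$v_2(c_1)=2$ and $v_2(c_2)\ge1$. As $v_2(T)=\tau$, we get
$v_2(\Omega(0))=4+\tau$.

Let $\Omega_m$ be the coefficient of $t_1^{[m_1]}t_2^{[m_2]}t_3^{[m_3]}$, and
suppose that $|m|=\sum m_i>0$. It remains to show that
$v_2(\Omega_m)>4+\tau+2\tau|m|$. The summands converge and are bounded by $1$ for
$v_2(r_i)\ge3/4$, that is, for $v_2(t_i)\ge-3/2$. Hence
$v_2(\Omega_m)\ge\frac52|m|-O(\log2|m|)$. This is enough for all but boundedly
many $m$ when $\tau<9/8$. For the others it suffices to prove that
$v_2(\Omega_m)\ge6+2|m|$.

Let $\mathcal O$ be the ring of integers of $\C_2$, and let $\mathcal R$ be the
completed divided power algebra over $\mathcal O$ in the $r_i$. Modulo
$2\mathcal R$, every element of $\mathcal O[[r]]$ is a combination of squarefree
monomials. So is $\exp(2ag_\epsilon)$, because the higher divided powers of
$2r_i$, and of any monomial of degree at least $2$, lie in $2\mathcal R$. The
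quotient of two of the four summands lies in $1+2\mathcal O[[r]]+4\mathcal R$. So
$2\sum_\epsilon c_\epsilon\exp(2ag_\epsilon)$ is $4$ times a combination of
squarefree monomials, modulo $8\mathcal R$. Each substitution $r_i\mapsto-2-r_i$
is trivial on $\mathcal R/2\mathcal R$, and $r_i$ has trace $-2$. Therefore
$\Omega$ is constant modulo $64\mathcal R$. Since
$(4t_i)^{[m]}=(r_i+r_i^{[2]})^{[m]}$ is $r_i^{[m]}$ plus an integral combination
of higher divided powers, this gives the required bound.
\end{proof}

Fix rational numbers $1<\tau_0<\tau_1$ in the range of Lemma \ref{kernel}. Define
a functional $\nu$ on polynomials of degree less than $N$ by
$$\nu(t^{[l]})=\varepsilon_l\,2^{7(N-l)/2}\,(a)_{\lfloor3(N-l)/2\rfloor},$$
where the $\varepsilon_l$ are units of $\C_2$. Put
$$\mu_\lambda=\nu\circ\adj(\lambda-U_N),\qquad
\Xi(a)=\prod_{\lambda}\mu_\lambda^{\otimes3}(\Omega).$$
The product is over the eigenvalues of $U_N$, so $\Xi$ is analytic for $|a|<2$.

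For $1<\tau<2$ we have $v_2(\nu(t^{[l]}))=(N-l)(1+3\tau)/2+O(1)$. By Lemma
\ref{halo} the term $l=n$ of $\nu(F)$ is, within a bounded factor, the largest.
We choose the $\varepsilon_l$ so that at one point with $\tau=\tau_1$ there is no
cancellation in any of these $N$ sums. We have
$\mu_{\lambda_n}=\prod_{m\ne n}(\lambda_n-\lambda_m)\cdot\nu(F)\mu/\mu(F)$. So
Lemmas \ref{halo} and \ref{kernel} give
\begin{equation}\label{Xi}
\tfrac13v_2(\Xi)\ge\sum_{m\ne n}\big(1+(1+\tau)\min(m,n)\big)
+\sum_n\Big(2\tau n+(N-n)\frac{1+3\tau}2\Big)+O(N)
\end{equation}
for $\tau_0\le\tau\le\tau_1$, with equality at the chosen point.

\subsection{Integer weights}

Let $a=2b+\xi$ be an integer at most $2A$. Let $0\le n<N$, with $3n+3\le b$. Put
$$D_j=2^\xi(-3)^b(16/9)^j,\qquad d_j=D_j\gamma_j,\qquad
\delta_j=v_2(d_j)=4j+O(\log K).$$
Note also that
\begin{equation}\label{nu}
v_2(\nu((u-2)^j))=5N-j+O(\log K).
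\end{equation}
Write $\lambda=d_n\eta$, where $\eta$ lies in the annulus
$|v_2(\eta)|\le C\log K$. The constant $C$ may be taken as large as we like.
Define
$$\Delta(\eta)=\frac{\det(\lambda-U_N)}{\lambda^{N-n}d_0\cdots d_{n-1}},\qquad
\m'=\frac{\gamma_n\lambda\,\mu_\lambda}{\lambda^{N-n}d_0\cdots d_{n-1}\,\nu((u-2)^n)},
\qquad\m=\lambda^{-1}\m'R .$$
If $\Delta(\eta)=0$, then $\m'=\m H$ on polynomials of degree less than $N$.

Let $M$ be a very small positive power of $K$, to be chosen in \S\ref{end}. Call
$(n,b)$ \emph{interior} if
$$\sqrt K\le n\le K/3,\qquad 3n+\sqrt K\le b\le A .$$
For such pairs we always take $\xi=0$. For fixed $n$, call a function of
$(b,\eta)$ \emph{tame} if for each fixed $c$ it is uniformly within $2^{-M^c}$ of
an element of $\C_2(b)[\eta^{\pm1}]$ of degree $M^{O_c(1)}$ in both variables. We
shall use only boundedly many $c$, so all the powers of $M$ that occur may be
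assumed smaller than $K^{1/10}$. An integral polynomial of degree $M^{O(1)}$ in
$M^{O(1)}$ tame functions, each bounded by $2^{M^{O(1)}}$, is tame.

\begin{lemma}\label{local}
On the annulus we have
$$|\Delta|\le\Lambda,\qquad|\m(v^j)|\le\Lambda4^{-(j-n)_+},\qquad
|\m'((u-2)^j)|\le\Lambda2^{j-n}.$$
For interior pairs, $\Delta$ and the $\m(v^j)$ with $|j-n|\le M^{O(1)}$ are tame.
\end{lemma}

\begin{proof}
Use the bases $(u-2)^j$ and $(v+4/3)^j$. We have
$$R(v+4/3)^j=D_j(u-2)^j\big(1+\tfrac43(u-2)\big)^{b-j}.$$
So $R$ has matrix $\bL\bD$, where $\bD=\mathrm{diag}(D_j)$ and $\bL$ is lower
unitriangular with $|(\bL^{\pm1})_{i,j}|\le4^{j-i}$. The matrix of $H$ is
$\bH=\bS'h\bS$, where $\bS$ and $\bS'$ are integral upper unitriangular changes
of basis and $|\bS'_{i,j}|\le4^{i-j}$. Truncate $\bL$, $\bD$ and $\bH$ to size
$N$. Then $U_N=\bL\bD\bH$. Write
$$\lambda\bL^{-1}-\bD\bH=\bD_+\bE,$$
where $\bD_+$ is diagonal, with entries $-D_j\gamma_n$ for $j<n$ and $\lambda$
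for $j\ge n$.

Define $\bE_0$ as follows. For $j<n$ its $j$th row is
$\gamma_n^{-1}\sum_{i<n}\bS'_{j,i}(h\bS)_i$, where $(h\bS)_i$ is the $i$th row of
$h\bS$. For $j\ge n$ it is the $j$th row of $\bL^{-1}$ with the first $n$ entries
replaced by zero. The matrix $\bE_0$ is block triangular. By Lemma \ref{fact} it
has determinant $\gamma_n^{-n}\gamma_0\cdots\gamma_{n-1}$, and its inverse is
bounded by $Q$. Hence $\bE=(1+\bC)\bE_0$, where the $j$th row of $\bC$ is bounded
by $Q4^{-|j-n|}$.

Only $O(\log K)$ rows of $\bC$ have norm greater than $1$. So $\det(1+\bC)$ and
$\adj(1+\bC)$ are bounded by $\Lambda$, and the off-diagonal entries in the $j$th
row of the adjugate are bounded by $\Lambda4^{-|j-n|}$. By (\ref{nu}) and the
decay of $\bL$, the row vector
$$\mathbf m=\nu((u-2)^n)^{-1}\,\nu\,\bE_0^{-1}\adj(1+\bC)$$
satisfies $|\mathbf m_j|\le\Lambda2^{(j-n)_+}$. Up to the sign $(-1)^n$ we have
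$$\Delta=\det(1+\bC),\qquad\m=\gamma_n\mathbf m\bD_+^{-1}\bD,\qquad
\m'=\gamma_n\lambda\,\mathbf m\bD_+^{-1}\bL^{-1}.$$
The three bounds follow.

By the same decay, indices at distance more than $M^{O(1)}$ from $n$ can be
discarded when we prove tameness. Let $m$ be one of the remaining indices. If
$m<n$, the $m$th column of $\bE_0^{-1}$ is
$$\sum_{l\le m}\frac{\gamma_n}{\gamma_l}\,P_l^*\big((v+4/3)^m\big)\,G_l,$$
and the $l$th coefficient is bounded by $Q4^{l-m}$. If $m\ge n$, it is the
polynomial $G$ with $HG=O(v^n)$ whose terms of degree at least $n$ are those of
the $m$th column of $\bL$. After truncating that column, $G$ becomes a combination
of the $G_l$ with $n\le l\le n+M^{O(1)}$, and the coefficients solve a
unitriangular system. In both cases Lemma \ref{fact} shows that the column is, up
to a negligible error, a tame combination of the $G_l$ with $l$ near $n$. By the
same lemma, $\nu(G_l)/\nu((u-2)^n)$ and the entries of $\bE G_l$ near the $n$th
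are tame. So the relevant entries of $1+\bC$ and of $\mathbf m$ are tame.
\end{proof}

\subsection{Very large weights}

Say that $(n,b)$ is \emph{$E$-degenerate} if, for $a=2b$, the function $\Delta$
has a zero in the annulus at which $v_2(\ell(\overline\m))>E$.

\begin{lemma}\label{jensen}
Let $1\le E\le K$, and let $b$ range over the integers in $[A/2,A)$.

\emph{(i)} For each $n$, the constant term of the Laurent polynomial $\Delta$ has
valuation greater than $E$ for a proportion $O(E^{-1}\log^2K)$ of the $b$.

\emph{(ii)} The proportion of the pairs $(n,b)$ with $n\le K/3$ which are
$E$-degenerate is $O(E^{-1}\log^3K)$.
\end{lemma}

\begin{proof}
Let $g$ be analytic for $|a|<2$, and let $\mathcal L$ be an affine function of
slope $O(K^3)$. Suppose that the supremum norm of $g$ has valuation at least
$\mathcal L(\tau_0)-B$ on the circle $\tau=\tau_0$, and at most
$\mathcal L(\tau_1)+B$ on the circle $\tau=\tau_1$, where $B=O(K)$. Then $g$ has
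at most $\mathcal L'+O(B)$ zeros $a_0$ with $v_2(4a_0)\ge\tau_1$. For each of
them discard a $2$-adically nearest integer in $[A,2A)$. Over the remaining
integers the mean of $v_2(a-a_0)$ is at most $1+O(K^{-7})$. Jensen's formula
therefore gives
\begin{equation}\label{mean}
\text{mean of }v_2(g(a))\le\mathcal L(3)+O(B+1).
\end{equation}
We apply this to $\Xi$ and to the coefficients of the characteristic polynomial
of $U_N$, discarding $O(K^3)$ integers in all.

We need the mean of $\delta_j$. A factor $i-b$ has mean valuation $1$, and a
factor $i-2b$ has mean valuation $2$ or $0$ according as $i$ is even or odd. So
the mean of $v_2(\gamma_j)$ over both parities of $a$ is
$-j+j+(j+1)-(j+\frac12)=\frac12$. Hence $\delta_j$ has mean $4j+1$. The errors
here are $O(K^{-5})$.

The constant term of $\Delta$ is, up to sign, the $n$th coefficient of the
characteristic polynomial divided by $d_0\cdots d_{n-1}$. By Lemma \ref{halo} and
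(\ref{mean}), that coefficient has mean valuation at most
$\sum_{j<n}(4j+1)+O(1)$. So the valuation of the constant term has mean at most
$O(1)$. It is at least $-O(\log^2K)$ by Lemma \ref{local}, and (i) follows.

For an eigenvalue $\lambda$ put $s=\min(v_2(\lambda),4N-4)$ and
$n=\lfloor s/4\rfloor$. We claim that
\begin{equation}\label{lower}
\tfrac13v_2\big(\mu_\lambda^{\otimes3}(\Omega)\big)\ge
\sum_{j<N}\min(s,\delta_j)+5N-(\xi+\tfrac14)s-O(\log^2K).
\end{equation}
Indeed, the sum on the right is $\delta_0+\dots+\delta_{n-1}+(N-n)s+O(\log^2K)$.
For even $a$ use (\ref{even}), (\ref{nu}) and the bound for $\m$. For odd $a$ use
the integrality of $\Omega$ and the fact that $\m'=\m H$ is bounded by $\Lambda$.
If $v_2(\lambda)>4N-4$, apply Lemma \ref{local} with $n=N-1$ on the circle
$v_2(\lambda)=4N-4$, and then use the maximum principle.

The bound for $\Delta$ estimates the Gauss norms of the characteristic
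polynomial. It gives
$$\sum_\lambda\min(s,s')\ge\sum_{i<N}\min(\delta_i,s')-O(\log^2K)$$
for $0\le s'\le4N-4$, and hence for all real $s'$. For $j\ge N-2$ we have
$\min(s,\delta_j)=s+O(\log K)$, and these two terms absorb the negative multiple
of $s$ in (\ref{lower}). So the right side of (\ref{lower}) is, within its error,
a constant plus a positive combination of functions $\min(s,s')$, of total weight
$O(N)$. Its sum over $\lambda$ is therefore at least
$$\sum_{i,j<N}\delta_{\min(i,j)}+5N^2-2(\xi+\tfrac14)N^2-O(N\log^2K).$$
The mean of this expression is
$$\sum_{i\ne j}\big(1+4\min(i,j)\big)+\tfrac{11}2N^2-O(N\log^2K).$$
Within its error, this is the right side of (\ref{Xi}) at $\tau=3$. By
(\ref{mean}), the sum over $\lambda$ of the differences between the two sides of
(\ref{lower}) has mean $O(N\log^2K)$.

For even $a$ the difference is $\frac13v_2(\ell(\overline\m))+O(\log^2K)$. This
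holds for each of the $O(\log K)$ values of $n$ whose annulus contains
$\lambda/d_n$. Part (ii) follows.
\end{proof}

\subsection{Return to the linear forms}

We also apply \S\ref{LU} to $X,Y,Z$ in degree $4b$, and mark the resulting
objects with a hat. We extend $\hat P_m^*$ to a $\sigma$-invariant functional on
$V_{4b}$. For an interior pair, and for indices in the window $|m-2n|\le3M$, put
$$\chi_m=(-1)^b\,\overline\m(\hat P_m),\qquad
\ell_{m_1,m_2,m_3}=\ell(\hat P^*_{m_1},\hat P^*_{m_2},\hat P^*_{m_3}),\qquad
\Sigma=\sum\chi_{m_1}\chi_{m_2}\chi_{m_3}\,\ell_{m_1,m_2,m_3}.$$
Each $\ell_{m_1,m_2,m_3}$ is a rational function of $b$, bounded by $Q$ at
interior pairs.

\begin{lemma}\label{window}
The $\chi_m$ are tame and bounded by $\Lambda$. If $\Delta(\eta)=0$, then
$|\Sigma-(-1)^b\ell(\overline\m)|\le2^{-M}$. If moreover $b\le K$, and $\lambda$
is attached by Lemma \ref{stab} to a form $f$ with $\Pi(f)=0$, then
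$|\Sigma|\le2^{-M}$.
\end{lemma}

\begin{proof}
We have $x^2=X^4(1-4\hat u)$ and $yz=-(YZ)^2(1+2\hat v)$. Hence
$$v=-\hat v^2\,\frac{1-4/\hat v}{1+2\hat v},\qquad
u=-\hat u^2\,\frac{1+2/\hat u}{1-4\hat u},$$
and $1+W$ is the trace for this double cover. By the residue theorem, the
coefficient of $v^i$ in $(1+W)\hat v^j$ is the constant term of the Laurent
expansion on $|\hat v|=1$ of
$$(-1)^b\,\hat v^j(1+2\hat v)^{-b}\,v^{-i}\,\frac{d\log v}{d\log\hat v}.$$
Likewise the coefficient of $u^i$ in $(1+W)\hat u^j$ is the constant term of
$\hat u^j(1-4\hat u)^{-b}u^{-i}\,d\log u/d\log\hat u$. Both coefficients are
bounded by $2^{-|j-2i|}$. Apart from the sign $(-1)^b$, both are congruent modulo
$2^r$ to polynomials in $b$ of degree at most $r$. So Lemma \ref{local} gives
$|\overline\m(\hat v^j)|\le\Lambda2^{-(j-2n)_+}$, and the first claim follows.

Suppose that $\Delta(\eta)=0$. Then $|\m(Hu^i)|\le\Lambda2^{-(n-i)_+}$. Since $H$
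commutes with $W$, we get
$|\overline\m(\hat P_m)|=|\overline\m(H\hat G_m)/\hat\gamma_m|\le\Lambda2^{(m-2n)/2}$
for $m\le2n$. Hence $(-1)^b\overline\m$ is within $\Lambda2^{-3M/2}$ of
$\psi=\sum\chi_m\hat P_m^*$ on integral forms. As $\Sigma=\ell(\psi)$, the second
claim follows.

Now let $b\le K$. The operator $U_N$ preserves $\mathcal P_b$, and its matrix on
the quotient is divisible by $16^{b+1}$. So restriction identifies the
$\lambda$-eigenfunctionals of $U_N$ with those of $U$ on $\mathcal P_b$. If
$\m\ne0$, the adjugate is non-zero and this space is a line. By Lemma \ref{stab},
$\overline\m\Tr$ is then a multiple of $\varphi_f$. So $\Pi(f)=0$ implies
$|(\psi\Tr)^{\otimes3}(\Theta)|\le2^{-M-1}$.

It remains to check that $(\psi\Tr)^{\otimes3}(\Theta)=6\ell(\psi)$. The
functional $\psi$ depends only on the jet of order $4n+6M$ at $X=0$. As $\Theta$
is divisible by $[P_1,P_2]^{2b}$, the form $(\psi\otimes\psi\otimes1)(\Theta)$ is
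divisible by $X^{4b-r}$, where $r=8n+12M-2b<4n-6M$. (It is zero if $r<0$.) Its
$\sigma$-invariant part is thus a combination of the $\hat G_l$ with $l<2n-3M$.
These are killed by $\psi$ and by $\psi\Tr$, because
$\Tr\hat G_l=\hat G_l+\hat\gamma_l\hat P_l$. By inclusion and exclusion, only the
six terms of $(\psi\Tr)^{\otimes3}$ involving three different powers of $\omega$
contribute. They are equal, since $\Theta$ is symmetric.
\end{proof}

The factors $\ell_{m_1,m_2,m_3}$ are not tame. They are controlled instead by the
following result, which is proved in the appendix.

\begin{proposition}\label{rec}
There is a square matrix $\bA$ over $\Q(n,b)$, of some size $r$, with the
following properties. For each $n$ in $[\sqrt K,K/3]$ there are a column vector
$\Gamma\in\Q(b)^r$ with $\Gamma(b+1)=\bA(b)\Gamma(b)$, and a set $\mathcal E$ of
$O(1)$ integers, such that:

\emph{(i)} If $3n+\sqrt K\le b\le b+j\le2A$ and $b,b+j\notin\mathcal E$, then the
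rational functions $\Gamma$ and $\bA_j=\bA(\,\cdot+j-1)\cdots\bA(\,\cdot\,)$ are
regular at $b$ and bounded there by $Q$.

\emph{(ii)} For indices in the window we have
$\ell_{m_1,m_2,m_3}=\mathbf c_{m_1,m_2,m_3}\Gamma$. The row vector
$\mathbf c_{m_1,m_2,m_3}\in\Q(b)^r$ has degree $M^{O(1)}$, and is bounded by $Q$
at the integers of $[A/2,A)$ outside $\mathcal E$.
\end{proposition}

\subsection{Propagation of zeros}

Let $d$ be a power of $2$ and let $b_0$ be an integer. Let $\mathbb D$ be the
disc $|b-b_0|\le|d|$, and let $\mathbb D'$ be the disc of twice the radius.

\begin{lemma}\label{SML}
There is a constant $c_0$, and for every $c\ge1$ a constant $c'$, with the
following property. Let $L\ge\log^3K$ and $dL^{c'}\le K$. Let $\br$ be a row
vector of analytic functions on $\mathbb D'$, bounded by $2^L$. Suppose that
$v_2(\br\Gamma)\ge L^{c'}$ at $K/(dL^4)$ or more integers of $\mathbb D$ in
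$[3n+\sqrt K,K]$. Then for some $l\le L^{c_0}$ there is a residue class modulo
$dl$, contained in $\mathbb D$, such that $v_2(\br\Gamma)\ge L^c$ at all but
$L^{c'}$ of its members in $[A/2,A)$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the Gauss norm of $\mathbb D$. It is invariant under
translation by $d$.

\emph{Estimates on the disc.} Let $p(b)$ be the denominator of $\bA$, and put
$p_d=\prod_{i<d}p(b+i)$. This polynomial has $O(1)$ zeros in $\mathbb D'$. Its
norm does not depend on $b_0$, and so bounds its value at every integer. By
Proposition \ref{rec}, the matrix $p_d\bA_d$, which is polynomial of degree
$O(d)$, is bounded by $Q\|p_d\|$ at more consecutive integers than its degree.
Binomial coefficients of degree $O(d)$ are $O(1)$ on $\mathbb D'$. So Newton
interpolation gives the same bound on all of $\mathbb D'$.

Put $\br_j(b)=\br(b+jd)\bA_{jd}(b)$, so that
$\br_j(b)\Gamma(b)=(\br\Gamma)(b+jd)$. Let $g$ be a minor formed from rows $\br_j$
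with $j\le J$, where $1\le J\le K$. Then $g=g_1/g_2$, where $g_1$ is bounded by
$2^{O(L+J\log K)}$ on $\mathbb D'$, and $g_2$ has norm $1$ and $O(J)$ zeros in
$\mathbb D'$. These zeros are integer translates of roots of $p$. So each is
equal to, or at distance at least $Q^{-1}$ from, any given integer $b$ of
$\mathbb D$ in $[0,2A]$. We draw two conclusions for such $b$.
\begin{itemize}
\item[(a)] If $g$ is regular at $b$, then $|g(b)|\le K^{O(J)}\|g\|$.
\item[(b)] If $\|g\|\ge2^{-E}$ with $E\ge L+J\log K$, then $g_1$ has $O(E)$ zeros
in $\mathbb D$. So $|g(b)|\ge2^{-E^2}$ with $O(E)$ exceptions.
\end{itemize}

\emph{A cube of zeros.} If a set has density $\theta$ in a long interval, then for
some $l=O(1/\theta)$ it meets its translate by $l$ in a set of density
$\gg\theta^2$. Apply this $r+1$ times. We obtain positive integers
$l_1,\dots,l_{r+1}$ with sum at most $L^{c_0}$, and $K/(dL^{c_0})$ starting
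points $b$, such that $v_2(\br_j\Gamma(b))\ge L^{c'}$ for all $j\in J_{r+1}$. Here
$J_i$ is the set of subset sums of $l_1,\dots,l_i$.

There are only boundedly many minors with rows in $J_{r+1}$. So for some bounded
$i$ the number $E=L^{4^i(c+c_0+1)}$ has the property that each of them has norm
either at least $2^{-E}$ or at most $2^{-E^4}$. We take $c'$ so large that
$L^{c'}\ge E^4L^{c_0}$. Define the rank of $J_i$ to be the largest size of a minor
of the first kind with rows in $J_i$. The ranks are non-decreasing and at most
$r$, so $J_{i-1}$ and $J_i$ have the same rank for some $i$. Put $l=l_i$. Let $g$
be a minor realising the rank of $J_{i-1}$, and let $\bB$ be the matrix of its
rows, which is empty if the rank is zero.

By Cramer's rule, $\br$ and the rows of $\bB(b+ld)\bA_{ld}(b)$ are within
$2^{-E^4+E}$, in norm, of combinations of the rows of $\bB(b)$ with coefficients
of norm $2^{O(E)}$. Iterating, for $k=O(E)$ the rows of $\bB(b+kld)\bA_{kld}(b)$
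are within $2^{-E^4+O(E^2)}$ of the row space of $\bB(b)$. So if we adjoin one of
these rows, or $\br$, to $\bB$, all maximal minors have norm at most
$2^{-E^4+O(E^2)}$.

\emph{Propagation.} Call an integer $b$ of $\mathbb D$ in $[3n+\sqrt K,A]$
\emph{clean} if $|g(b)|\ge2^{-E^2}$ and $b+jd\notin\mathcal E$ for all
$j\in J_{r+1}$. By (b), all but $O(E)$ are clean. So some starting point $b_1$ is
clean. Let $b_1<b_2<\cdots$ be the clean integers from $b_1$ onwards in its class
modulo $ld$. The gaps are $O(Eld)$. Put $S_i=\ker\bB(b_i)$. By (a), applied to the
minors above, the matrix $\bA_{b_{i+1}-b_i}(b_i)$ carries each $\mathbf x\in S_i$
to within $2^{-E^3}|\mathbf x|$ of $S_{i+1}$. Also
$|\br(b_i)\mathbf x|\le2^{-E^3}|\mathbf x|$.

Since $b_1$ is a starting point, some $\mathbf x_1\in S_1$ is within $2^{-E^3}$
of $\Gamma(b_1)$. Choose $\mathbf x_{i+1}\in S_{i+1}$ nearest to the image of
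$\mathbf x_i$. Then $\mathbf x_i-\Gamma(b_i)$ is the sum of the errors made at
the earlier steps, each multiplied by a single matrix $\bA_j$. By Proposition
\ref{rec}(i), the ultrametric inequality and induction, it is at most $Q2^{-E^3}$.
Hence $v_2(\br\Gamma(b_i))\ge E^2\ge L^c$ for every $i$.
\end{proof}

\subsection{Counting the exceptions}\label{end}

We use the following theorem of Dwork, Robba and van der Poorten \cite{DR},
\cite{DP}, in the form given in \cite[\S4]{BB}. \emph{Let $P\in\C_2[b,\eta]$ have
degree $D$ in $\eta$. If the resultant of $P$ and $\partial P/\partial\eta$ has
no zero in the disc $|b-b_0|<\varrho$, then the roots $\eta(b)$ of $P$ are
analytic for $|b-b_0|<\varrho/(2D)$.}

\begin{proof}[Proof of Theorem \ref{period}]
Let $L=K^\varepsilon$, with $\varepsilon$ small. Take $c=c_0+3$ in Lemma
\ref{SML}, and put $M=L^{c'+3}$. For each $n$ in $[\sqrt K,K/3]$ choose
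approximations $\widetilde\Delta$ and $\widetilde\chi_m$ to $\Delta$ and $\chi_m$,
with error $2^{-M}$ and degree $M^{O(1)}$. Let $\widetilde\Sigma$ be the
resulting approximation to $\Sigma$.

Let $\mathcal Z$ be the set of zeros and poles of the non-zero coefficients of
$\widetilde\Delta$, of the $\widetilde\chi_m$ and of the
$\mathbf c_{m_1,m_2,m_3}$, together with the zeros of the above resultant for the
squarefree part of the numerator of $\widetilde\Delta$. It has $M^{O(1)}$
elements. Let $D=M^{O(1)}$ bound the degree of that numerator. Whatever $d$ is,
only $M^{O(1)}$ classes modulo $d$ come within distance $8D|d|$ of $\mathcal Z$.
We choose $d=M^{O(1)}$ so that these form a proportion at most $1/L$ of all
classes, and call the others \emph{regular}. We take $\varepsilon$ small enough
that $dL^{c'}\le K^{1/10}$.

On the disc $\mathbb D'$ of a regular class, the non-zero roots $\eta_j(b)$ of
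$\widetilde\Delta$ are analytic. These roots, and all the coefficients listed
above, have constant absolute value there, since they have no zeros or poles. In
particular the row vectors
$$\br^{(j)}(b)=\sum(\widetilde\chi_{m_1}\widetilde\chi_{m_2}
\widetilde\chi_{m_3})(b,\eta_j(b))\;\mathbf c_{m_1,m_2,m_3}(b)$$
are analytic and bounded by $\Lambda$ on $\mathbb D'$ whenever $\eta_j$ lies in
the annulus. We have $\br^{(j)}\Gamma=\widetilde\Sigma(b,\eta_j(b))$.

Call a regular class \emph{good} for $n$ if the constant term of
$\widetilde\Delta$ has valuation at most $L^2$ on it, and if fewer than a
proportion $\frac12L^{-c_0}$ of its members $b\in[A/2,A)$ give
$\frac12L^c$-degenerate pairs $(n,b)$. By Lemma \ref{jensen}, all but a
proportion $O(1/L)$ of the pairs consisting of an $n$ and a class are good.

On a good class, $\Delta$ and $\widetilde\Delta$ are bounded by $\Lambda$ on an
annulus slightly wider than the one we use, and their constant terms have
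valuation at most $L^2$. So each has $O(L^2)$ zeros in our annulus. As they
differ by at most $2^{-M}$, every zero $\eta$ of one has a zero $\eta'$ of the
other with $v_2(\eta-\eta')\gg M/L^2=L^{c'+1}$.

Call an interior pair $(n,b)$ with $b\le K$ \emph{bad} if some form $f$ of weight
$4b+2$ has $\Pi(f)=0$ and a root $\alpha$ with $4n\le v_2(\alpha)<4n+4$. If $b$
lies in a good class and outside $\mathcal E$, then Lemma \ref{window} gives
$v_2(\br^{(j)}\Gamma(b))\ge L^{c'}$ for one of $O(L^2)$ indices $j$. Suppose that
one index $j$ occurred for $K/(dL^4)$ values of $b$ in the class. By Lemma
\ref{SML} we would have $v_2(\br^{(j)}\Gamma(b))\ge L^c$ for more than a
proportion $\frac12L^{-c_0}$ of the members of the class in $[A/2,A)$. Moving
$\eta_j(b)$ to a nearby zero of $\Delta$ and applying Lemma \ref{window} again, we
would find that all these members are $\frac12L^c$-degenerate. This contradicts
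goodness. So a good class contains $O(K/(dL^2))$ bad values of $b$, and there are
$O(K^2/L)$ bad pairs in all.

Finally we pass from pairs to forms. Let $B=\lfloor L^{1/2}\rfloor$. For each
$b\le K$, divide the values of $n$ for which $(n,b)$ is interior into blocks
$[iB,(i+1)B)$, ignoring those that meet the ends of the range. Discard a block if
it contains a bad pair. Discard it also if the constant term of $\Delta$ has
valuation greater than $L^{1/4}$ at one of its two endpoints. On a regular class
this last condition does not depend on $b$, so Lemma \ref{jensen}(i) applies to
it. The discarded blocks have total length $O(K^2L^{-1/5})$.

At an endpoint $n$ of a remaining block, the dominant terms of $\Delta$ on the
circle $v_2(\lambda)=4n$ have exponents $O(L^{1/4})$. So $U_N$ has $n+O(L^{1/4})$
eigenvalues of valuation less than $4n$. Each remaining block therefore accounts
for $B+O(L^{1/4})$ eigenvalues. These have valuation less than $2b$, so by Lemma
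\ref{stab} they belong to distinct forms, and all these forms have $\Pi(f)\ne0$.
We have found $\sum_{b\le K}b/3-O(K^2L^{-1/5})$ such forms, out of
$\sum_{b\le K}(\lfloor b/3\rfloor+1)$. The theorem follows with
$\delta=\varepsilon/5$.
\end{proof}

\section{Extensions and Limitations}

\subsection{Why is it not enough to count zeros?}

Jensen's formula allows the period about a constant times $n$ zeros on the part
of the eigencurve of slope near $4n$. For $n$ comparable to $K$, this is also the
order of magnitude of the number of classical points there with $b\le K$. So a
count of zeros cannot by itself exclude a positive proportion of exceptions. The
recurrence is what shows that the zeros avoid the small integers. We have not
computed $\delta$, and the value given by the proof is very small.

\subsection{Other signs and levels}

If $4\mid k$ and $a_3(f)>0$, then the symmetric cube has sign $+1$ but
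$L(1/2,f)=0$. The trilinear period vanishes, and we prove nothing about these
forms. Nor do we prove Conjecture \ref{conj} in any level other than $3$. Lemma
\ref{fact}, Proposition \ref{rec} and Lemma \ref{SML} do not involve the level.
Lemmas \ref{halo} and \ref{kernel}, which rule out cancellation in the period,
are special to our quaternion algebra.

\subsection{Odd primes}

The prime $2$ is convenient because $\mathbf P^1(\mathbf F_2)$ has three points,
so that the differential equation in Lemma \ref{fact} is determined by its
exponents and its symmetry. For a general prime $p$ one expects an equation with
$p+1$ singular points and with accessory parameters. We do not know an analogue of
Proposition \ref{rec} in that setting.

\section{Appendix: A recurrence in the weight.}

Here we prove Proposition \ref{rec}. Only the linear forms $X,Y,Z$ occur, so we
drop the hats. Put $a=2b$, $k=4b$ and $h=4n$. Until the last step, $b$ is an
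integer which is very large compared with all other parameters.

Let $\bG_m=(G_m^X,G_m^Y,G_m^Z)$. At the point $X=0$ we call
$$\bG^{(1)}=G^X,\qquad\bG^{(2)}=G^Y+G^Z,\qquad\bG^{(3)}=G^Y-G^Z$$
the components of \emph{types} $1$, $2$ and $3$. For $\bG_m$ they are the three
local solutions of the equation in Lemma \ref{fact}. Their orders are $k-2m$,
$2m$ and $1$, and their leading coefficients are $\pm1$, $\pm\gamma_m$ and a
number $o_m$. For $m\ge1$, $o_m$ is $\pm2$ times the coefficient of $u$ in $G_m$.
This is an explicit product, and it has the properties stated for $\gamma_m$ in
Lemma \ref{fact}. After division by the leading coefficient, the $r$th Taylor
coefficient of each component is a rational function of $m$ and $b$ of degree
$O(r)$. For a vector $\Psi$ in the dual space we define components by
$\Psi\cdot\bG=\sum\Psi_{(i)}\bG^{(i)}$. Types at $Y=0$ and $Z=0$ are defined by
symmetry.

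The vectors $\bG_m$ are all proportional at the zeros of $q$, which are the fixed
points of $\omega$. So
$$\Psi_m=\frac{\bG_m\times\bG_{m+1}}{\gamma_m\,q\,(XYZ)^k}\,(X\,dY-Y\,dX)$$
has poles only at $XYZ=0$. It is $S_3$-equivariant, and its three components have
orders at least $2m+1-k$, $-2m-1$ and $-2$.

\begin{lemma}\label{residue}
For suitable signs, the vector
$\Psi_m^*=(2\gamma_m/o_m)(\pm\Psi_m\pm\Psi_{m-1})$ satisfies
$P_m^*(F)=\Res_{X=0}F\,\Psi^*_{m,(2)}$.
\end{lemma}

\begin{proof}
The differential $\Psi_m\cdot\bG_j$ is invariant under $S_3$. So its three
residues are equal, and hence zero. For $j\le m$ the term of type $1$ is regular
at $X=0$, and the term of type $3$ has residue $\pm o_j/2$, with a sign
independent of $j$. So $\gamma_jP_j\Psi_{m,(2)}$ has residue $\mp o_j/2$ for
$j\le m$. It has no pole for $j>m$. Now take the difference of the statements for
$m$ and $m-1$.
\end{proof}

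It follows that
\begin{equation}\label{res}
\ell_{m_1,m_2,m_3}=\Res\big(\Theta\,\Psi^*_{m_1}\otimes\Psi^*_{m_2}\otimes\Psi^*_{m_3}\big).
\end{equation}
Here $\Res$ is the iterated residue of the component of type $(2,2,2)$ at the
point where $P_1,P_2,P_3$ are the three zeros of $XYZ$. It kills exact forms. The
form in (\ref{res}) is invariant under the diagonal action of $S_3$, because $a$
is even.

The space of triples of distinct points of the line away from $XYZ=0$ is the
moduli space $M_{0,6}$. Let $\mathcal X$ be its stable compactification over
$\Z_2$. It is smooth and projective, and its boundary has relative normal
crossings. The boundary divisors are of two kinds. On $D_I$ the points $P_i$ with
$i\in I$ meet each other. On $D_{I,p}$ they meet at a zero $p$ of $XYZ$.

A \emph{profile} $s$ assigns an integer to each $D_I$, and an integer to each
$D_{I,p}$ together with a choice of types for the indices in $I$. We consider only
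$S_3$-invariant profiles. Let $\mathcal C(s)$ be the complex of sheaves of
integral forms on $\mathcal X$ with values in $(\Z_2^3)^{\otimes3}$ and poles on
the boundary, whose components have at least the prescribed orders as logarithmic
forms. Its differential is the exterior derivative. We write $\mathbb H(s)$ for
its third hypercohomology group.

\begin{lemma}\label{poles}
Let $s'\le s$ be profiles. Say that $j$ is \emph{crossed} if $s'\le j<s$ for some
divisor and types, and suppose that $0$ is not crossed. Then
$\mathbb H(s)\to\mathbb H(s')$ is an isomorphism after inverting $2$. Every
invariant class in $\mathbb H(s')$, when multiplied by $2^{O(1+e)}$, comes from an
invariant class in $\mathbb H(s)$, where $e$ is the largest valuation of a crossed
integer. In computing $e$ one may ignore one even integer crossed for the types
$(1,1,3)$ and their permutations.
\end{lemma}

\begin{proof}
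We change the profile on one divisor and one choice of types at a time, which
takes boundedly many steps. The three zeros of $XYZ$ are distinct modulo $2$. So
locally on $\mathcal X$ the complex is, up to a bounded power of $2$, the direct
sum of its components. Choose \'etale coordinates adapted to the boundary, with
$T=0$ the divisor in question. As in \cite[\S2.2]{AKR}, the quotient complex is
graded by the powers $T^j$ with $j$ crossed. The Lie derivative along
$T\partial/\partial T$ is homotopic to zero, and it acts by $j$ on the $j$th
piece. So the cohomology sheaves of the quotient are killed by $2^{O(1)+e}$. This
proves everything but the last sentence, since passing to invariants costs only a
factor $6$.

For the last sentence, treat the chosen even integer $j$ as a step by itself. The
three divisors $D_{I,p}$ with $I=\{1,2,3\}$ are disjoint. The transposition fixing
$p$ acts trivially on $D_{I,p}$, by $-1$ on its normal bundle, and by $-1$ on the
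constant vectors of type $(1,1,3)$. So it acts on the part of the quotient complex
supported there by $(-1)^{j+1}=-1$. The invariants in the hypercohomology of the
quotient are therefore killed by $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rec}]
Fix a sufficiently ample invariant divisor $\mathcal H$ which is a combination of
all the boundary divisors with positive coefficients. Put
$(\epsilon_1,\epsilon_2,\epsilon_3)=(k-h,h,1)$. Let $s_b$ be the profile
$$a\binom{|I|}2-\sum_{i\in I}\epsilon_{\mathrm{type}(i)}-\mathrm{mult}(\mathcal H),$$
where the sum is omitted for the divisors $D_I$. Up to bounded constants, its
values are $a$ and $3a$ on the $D_I$, and as follows on the $D_{I,p}$.
$$\begin{array}{c|ccccccccc}
\text{types}&1&2&3&11&12&13&22&23&33\\\hline
s_b&h-2a&-h&0&2h-3a&-a&h-a&a-2h&a-h&a
\end{array}$$
$$\begin{array}{c|ccccccc}
\text{types}&111&112&113&122&123&133&i\text{ twos and }3-i\text{ threes}\\\hline
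s_b&3h-3a&h-a&2h-a&a-h&a&a+h&3a-ih
\end{array}$$
The entry marked $0$ is a negative constant.

\emph{A basis.} Let $T$ be a coordinate with values $0,1,\infty$ at the zeros of
$XYZ$. Put $\partial=T(T-1)\,d/dT$ and $\bG=\bG_{2n}/\gamma_{2n}$. Counting zeros
shows that the Wronskian of $\bG_{2n}$ is a constant times $(XYZ)^{k-2}$. The
constant is $\pm\frac12\gamma_{2n}o_{2n}\prod_{i<j}(\epsilon_i-\epsilon_j)$. Pair
our forms with the $27$ tensors
$$\Theta^{-1}\,\partial^i\bG\otimes\partial^j\bG\otimes\partial^l\bG,\qquad
0\le i,j,l\le2 .$$
The exponents $\epsilon_i$ are distinct. So over $\Q_2$ this identifies each term
of $\mathcal C(s_b)$ with the logarithmic forms tensored with a sum of $27$ line
bundles which do not depend on $n$ or $b$. They are the twists by $\mathcal H$ of
the pull-backs of $\mathcal O(i,j,l)$ from $(\mathbf P^1)^3$. We call this
identification the \emph{frame}. In the frame, the differential and the action of
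$S_3$ are given by fixed rational functions of $n$ and $b$.

By the choice of $\mathcal H$ these bundles have no higher cohomology, over $\Z_2$
or over $\Q_2$. So the invariant part of $\mathbb H(s_b)[1/2]$ is the cokernel of
$d$ on invariant global sections. This is the cokernel of a fixed matrix over
$\Q(n,b)$. Choose invariant forms $\omega_1,\dots,\omega_r$, with coordinates in
$\Q(n,b)$, which give a basis of the generic cokernel. They specialise to a basis
wherever a certain fixed polynomial $F(n,b)$ is non-zero. Let $\mathcal E$ be the
set of integer zeros of $F(n,\cdot\,)$, and put $\Gamma_i=\Res\omega_i$. For fixed
$n$ this is a rational function of $b$.

The integral structure of $\mathcal C(s_b)$ differs from that of the frame by a
factor controlled by the Gauss norm of $\bG$ and the Wronskian. So the lattice
spanned by the $\omega_i$, and the lattice of invariant integral classes, contain
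each other up to a bounded power of
\begin{equation}\label{distort}
\max\Big(2,\ |F(n,b)|^{-1},\ \|\bG_{2n}\|,\ |\gamma_{2n}|^{\pm1},\
|o_{2n}|^{\pm1},\ |\epsilon_i-\epsilon_j|^{-1}\Big).
\end{equation}
The Gauss norms of the $\omega_i$, and hence the $\Gamma_i$, obey the same bound.

\emph{Changing the weight.} The forms $\omega_i(b+j)$ are sections of
$\mathcal C(\min(s_b,s_{b+j}))$. By Lemma \ref{poles} their classes are unique
combinations of the $\omega_i(b)$. Call the matrix of coefficients $\bA_j(b)$.
Each entry of $s_b$ is monotone in $b$, so uniqueness gives
$\bA_j(b)=\bA_1(b+j-1)\cdots\bA_1(b)$.

The matrix relating the frames at $b$ and $b+1$ has poles of bounded order. It is
therefore determined by boundedly many Taylor coefficients of the local
solutions, and it is rational in $n$ and $b$. So $\bA=\bA_1$ is found by solving a
fixed linear system in the global sections of $\mathcal C(s_b-c\mathcal H)$, for a
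constant $c$, and it has entries in $\Q(n,b)$. As $\Res$ kills exact forms, we get
$\Gamma(b+1)=\bA(b)\Gamma(b)$.

\emph{Changing the indices.} For indices in the window, the form in (\ref{res}) is
a section of $\mathcal C(s_b-cM\mathcal H)$. Its coordinates in the frame are
products of functions $\Psi_m^*\cdot\partial^i\bG$. These have poles of order
$O(M)$ at three points and no others. Their first $O(M)$ Laurent coefficients at
$X=0$ involve only the normalised Taylor coefficients of the local solutions, and
the ratios $\gamma_{m'}/\gamma_{m''}$ and $o_{m'}/o_{m''}$ for indices within
$O(M)$ of $2n$. So the coordinates are rational in $b$, of degree $M^{O(1)}$.
Reducing the form to the basis $\omega_i$ is a linear system of size $M^{O(1)}$.
Cramer's rule gives $\mathbf c_{m_1,m_2,m_3}$, of degree $M^{O(1)}$.

\emph{The bounds.} All these identities hold for large integers, and hence as
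identities of rational functions. Let $b$ now be as in the proposition, and let
$b'$ tend to infinity in $\mathbf R$ and to $b$ in $\Z_2$. The quantity
(\ref{distort}) at $b'$ tends to its value at $b$, which is at most $Q$ by Lemma
\ref{fact}. The same holds at $b'+j$, and for the Gauss norms of the $\Psi^*_m$.
The crossed integers at $b'$ tend to those at $b$.

In (ii) we have $b\ge A/2$ and $h\ge4\sqrt K$. So the table shows that the
limiting crossed integers are non-zero, and they are $O(A)$. In (i), only the
entries of the table which decrease with $a$ are crossed. Since $a>3h/2$, all of
these are negative, except possibly the entry $2h-a$ for the types $(1,1,3)$. So
the limiting crossed integers are again non-zero and $O(A)$, apart from at most
one. That one is even and belongs to the types $(1,1,3)$, so Lemma \ref{poles}
allows us to ignore it.

In both cases $e=O(\log K)$. Hence $\Gamma(b')$, $\bA_j(b')$ and
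$\mathbf c_{m_1,m_2,m_3}(b')$ are eventually bounded by $Q$. A rational function
which is bounded along a sequence tending to $b$ is regular at $b$, and satisfies
the same bound there.
\end{proof}

\end{document}
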